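\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,times}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\allowdisplaybreaks

\title{Capacitated Network Design via Geometric Set Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the capacitated $k$-edge-connected spanning subgraph problem. Given an $n$-vertex graph whose edges have costs and capacities, the task is to buy a cheapest set of edges that puts capacity at least $k$ across every cut. We give a deterministic $O(\log\log n)$ approximation. The best previous ratio in terms of $n$ was $O(\log n)$, due to Chakrabarty, Chekuri, Khanna and Korula (2011). We obtain the same exponential improvement for $(p,q)$-flexible graph connectivity, for all $p$ and $q$.

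\medskip

Both problems reduce to covering the near-minimum cuts of a graph by edges with capacities. Capacitated covering problems can often be solved through geometric set cover, as in the framework of Bansal and Batra. But cuts come with no geometry, and their shallow-cell complexity is quadratic even when the graph is a cycle.

\medskip

We show that the edges crossing a near-minimum cut, above any capacity threshold, split into a constant number of three-dimensional orthants, drawn from polylogarithmically many arrangements. This gives an $O(\log\log n)$ approximation for covering near-minimum cuts with arbitrary demands and cut-dependent capacities. In this generality, the bound matches the integrality gap of the knapsack cover relaxation.
\end{abstract}

\section{Introduction}
In the \emph{capacitated $k$-edge-connected spanning subgraph} problem (Cap-$k$-ECSS), we are given a multigraph $G=(V,E)$ on $n$ vertices and a number $k>0$. Each edge $e$ has a cost $w_e\ge 0$ and a capacity $u_e>0$, and can be bought at most once. We seek a cheapest $F\subseteq E$ in which every cut has capacity at least $k$. The problem contains minimum spanning tree and $k$-edge-connected spanning subgraph, and on two vertices it is knapsack cover.

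With unit capacities there are classical $2$-approximations, but general capacities have proved much harder. Goemans et al.~\cite{GGPSTW} gave an $O(k)$ approximation for integer capacities. Carr, Fleischer, Leung and Phillips~\cite{CFLP} introduced the knapsack cover (KC) inequalities in order to attack capacitated network design. Using these, Chakrabarty, Chekuri, Khanna and Korula~\cite{CCKK} obtained an $O(\log n)$ approximation. Later work improved the dependence on the capacities~\cite{BCHI,BCGI}, down to $O(\log(k/u_{\min}))$~\cite{BCKS}. As far as we know, no $o(\log n)$ approximation was known for general capacities.

Over the same period, KC inequalities became much more powerful for covering problems that have geometric structure. Chakrabarty, Grant and K\"onemann~\cite{CGK} reduced capacities to priorities, and quasi-uniform sampling~\cite{Var,CGKS,BP} made it possible to round the resulting instances with sublogarithmic loss. Bansal and Batra~\cite{BB} extended the approach to non-uniform capacities by treating capacity as an extra coordinate, which gave an $O(1)$ approximation for general scheduling on multiple machines. It is natural to ask whether these methods also help for the network design problem that KC inequalities were invented for.

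\subsection{Our Results}
We show that they do, and improve the ratio of \cite{CCKK} exponentially.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial time $O(\log\log n)$ approximation for Cap-$k$-ECSS. The same bound holds for the integrality gap of the LP relaxation with KC inequalities.
\end{theorem}

Our second application is \emph{$(p,q)$-flexible graph connectivity} ($(p,q)$-FGC)~\cite{AHM,BCHI}. Here each edge is safe or unsafe, and we seek a cheapest spanning subgraph that stays $p$-edge-connected after the failure of any $q$ unsafe edges. Constant factors are known for several small values of $p$ or $q$ (see e.g.~\cite{BCHI,BCGI,CJ,BCKS}). For general $p$ and $q$, the best ratio we know of is the $O(\log n)$ of Ibrahimpur and V\'egh~\cite{IV}.

\begin{theorem}\label{thm:fgc}
There is a deterministic polynomial time $O(\log\log n)$ approximation for $(p,q)$-FGC, where $p\ge1$ and $q\ge 0$ are part of the input.
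\end{theorem}

\paragraph{Covering near-minimum cuts.}
A greedy algorithm buys a quarter of the required connectivity at constant loss. Every cut that is still deficient is then within a constant factor of the minimum cut of the graph bought so far. This leads to the following \emph{$\alpha$-cut cover} problem, for an integer $\alpha\geq 1$.

We are given a weighted graph $H$ on $V$ in which every cut has weight at least $\lambda>0$, and a list $\cC$ of cuts of weight at most $\alpha\lambda$. We are also given a set $E$ of candidate edges on $V$, with costs $w_e$ and priorities $u_e$. Each cut $X\in\cC$ has a demand $d_X$ and a non-negative, non-decreasing \emph{profile} $g_X$. An edge $e$ crossing $X$ contributes capacity $c_e(X)=g_X(u_e)$ to it. The goal is to meet all demands at minimum cost. Ordinary capacities are the case $g_X(u)=u$. In general the capacities are non-uniform in the sense of \cite{BB}.

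\begin{theorem}\label{thm:cover}
There is a deterministic polynomial time algorithm for $\alpha$-cut cover whose cost is at most $O(\alpha^2\log(\alpha\log n))$ times the value of the KC relaxation.
\end{theorem}

The existing geometric results do not apply to this problem directly. Suppose that $H$ is a cycle and there is one candidate edge parallel to each cycle edge. Every pair of candidates is exactly the set crossing some minimum cut. So the shallow-cell complexity is quadratic, and quasi-uniform sampling gives only $O(\log n)$.

\paragraph{Finding the geometry.}
Our main idea is to sample with respect to \emph{pieces} of cuts. We find $O(\alpha\log n)$ linear orders of $V$ such that each cut in $\cC$ is a union of $O(\alpha)$ intervals in one of them. Given an order, an edge becomes a point in $\R^3$, whose coordinates are its two endpoints and its priority. The edges that cross a cut and exceed a priority threshold then form $O(\alpha^2)$ boxes. Each box splits into four orthants, taken from $O(\log^2 n)$ arrangements of linear shallow-cell complexity. Altogether the pieces have near-linear complexity, with an overhead of only $O(\alpha\log^3 n)$, and sampling loses the logarithm of this overhead.

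The individual tools are not new. Combining KC inequalities with the small number of near-minimum cuts is the approach of \cite{CCKK}. The orders come from spanning trees that cross near-minimum cuts few times, as in Karger's minimum cut algorithm~\cite{Kar}. Splitting boxes into anchored pieces is a standard device for $\eps$-nets~\cite{AES}, and its effect on shallow-cell complexity is studied in \cite{CDFSW}. The passage from thresholds to capacities follows \cite{CGK,BB}. Our contribution is the geometric representation of cuts that lets these tools work together.

\paragraph{Some consequences.}
Table~\ref{tab} lists the applications. The last row concerns nearly uniform requirements, where each cut needs a capacity between $k$ and $\gamma k$ for a constant $\gamma$.

\begin{table}[h]
\centering
\begin{tabular}{||c|c|c||}
\hline
Problem & Previous ratio & This paper\\
\hline\hline
Cap-$k$-ECSS & $O(\log n)$ \cite{CCKK}, \ $O(\log(k/u_{\min}))$ \cite{BCKS} & $O(\log\log n)$\\
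\hline
$(p,q)$-FGC & $O(\log n)$ \cite{IV} & $O(\log\log n)$\\
\hline
Nearly uniform requirements & $O(\log n)$ \cite{CCKK} & $O(\log\log n)$\\
\hline
\end{tabular}
\caption{Applications of our result.}\label{tab}
\end{table}

The dependence on $n$ in Theorem~\ref{thm:cover} is the best possible.

\begin{theorem}\label{thm:gap}
The KC relaxation of $\alpha$-cut cover has integrality gap $\Omega(\log\log n)$, even if $\alpha=1$, the graph $H$ is a cycle, and $g_X(u)=u$ for all $X$.
\end{theorem}

This is not a lower bound for Cap-$k$-ECSS, and we do not settle whether that problem has an $O(1)$ approximation. The demands that arise there have the special form ``$k$ minus a cut function''. Our rounding ignores this, and Theorem~\ref{thm:gap} shows that no rounding which works for arbitrary demands can do better.

\subsection{Preliminaries}\label{sec:prel}
Logarithms are to base $2$, and we assume $n\ge4$. A \emph{cut} is a set $\emptyset\neq X\subsetneq V$, identified with its complement. We write $\delta(X)$ for the edges of $E$ with exactly one endpoint in $X$, and $\delta_\theta(X)=\{e\in\delta(X):u_e\ge\theta\}$. For a vector $y$ indexed by $E$ and a set $S\subseteq E$, let $y(S)=\sum_{e\in S}y_e$.

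\paragraph{Near-minimum cuts.} We use one external fact about cuts.

\begin{theorem}[\cite{KS,NNI}]\label{thm:count}
Let $\alpha\ge 1$ be an integer and let $H$ be a weighted graph whose minimum cut is at least $\lambda>0$. Then $H$ has at most $n^{2\alpha}$ cuts of weight at most $\alpha\lambda$. They can be listed deterministically in time $n^{O(\alpha)}$ times a polynomial in the input size.
\end{theorem}

\paragraph{Knapsack cover (KC) inequalities.}
For a cut $X$ and a set $A\subseteq E$, the residual demand is $d_X(A)=\max\{0,\,d_X-\sum_{e\in A\cap\delta(X)}c_e(X)\}$. The KC relaxation minimizes $w\cdot x$ over $x\in[0,1]^E$ subject to
\begin{equation}\label{eq:kc}
\sum_{e\in\delta(X)\setminus A}\min\{c_e(X),d_X(A)\}\,x_e\ \ge\ d_X(A)\qquad\text{for all } X\in\cC,\ A\subseteq E.
\end{equation}
For Cap-$k$-ECSS, $\cC$ consists of all cuts, $d_X=k$ and $c_e(X)=u_e$. As in \cite{CFLP}, we never need to solve such an LP exactly.

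\begin{lemma}[\cite{CFLP}]\label{lem:ell}
Consider a feasible LP over $[0,1]^E$ with non-negative costs $w$ and value $\LP$. Suppose that its inequalities are indexed by sets $A\subseteq E$, and that those for a given $A$ can be listed in polynomial time. Given an integer $B\geq 1$, we can find in polynomial time an $x\in[0,1]^E$ with $w\cdot x\le 2\LP$ that satisfies the inequalities for the set $A=\{e:x_e\ge1/B\}$.
\end{lemma}
\begin{proof}
For a bound $W$, run the ellipsoid method with the extra constraint $w\cdot x\le W$. At each query point $x$ that lies in $[0,1]^E$ and obeys this bound, test only the inequalities for $A=\{e:x_e\geq 1/B\}$, and stop if they hold. If $W\ge\LP$, the method cannot certify infeasibility, so it stops at such a point. Try $W=0$ and then increasing powers of two. There are polynomially many relevant powers, since $\LP$ has polynomial bit length.
\end{proof}

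\paragraph{Geometric set cover.}
The following is a form of shallow-cell complexity~\cite{CGKS}.

\begin{definition}
Let $\cR$ be a family of subsets of $E$, called \emph{ranges}, and let $\phi\ge2$. The \emph{traces} of $\cR$ on $F\subseteq E$ are the distinct non-empty sets $R\cap F$ with $R\in\cR$. We say that $\cR$ is \emph{$\phi$-sparse} if, for every $F\subseteq E$ and $t\ge1$, it has at most $\phi\, t^2|F|$ traces on $F$ of size at most $t$.
\end{definition}

We need a version of quasi-uniform sampling with additive error. It is an adaptation of \cite{Var,CGKS,BP}, and we prove it in Appendix~\ref{app}.

\begin{lemma}\label{lem:sample}
There is an absolute constant $C$ such that the following holds. Given a $\phi$-sparse family $\cR$, costs $w\geq 0$ and $y\in[0,1]^E$, we can find in deterministic polynomial time a set $F\subseteq E$ with $w(F)\le4\,w\cdot y$ and
\[|F\cap R|\ \ge\ y(R)/2-C\log\phi\qquad\text{for all }R\in\cR.\]
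\end{lemma}

\subsection{Organization and Overview}
Section~\ref{sec:geom} gives the greedy first phase and the geometric representation of near-minimum cuts. Section~\ref{sec:cover} uses this representation to prove Theorem~\ref{thm:cover}. We deduce Theorem~\ref{thm:main} in Section~\ref{sec:ecss} and Theorem~\ref{thm:fgc} in Section~\ref{sec:appl}. Section~\ref{sec:gap} proves Theorem~\ref{thm:gap}.

\section{Geometric view of capacitated network design}\label{sec:geom}

\paragraph{Getting a near-minimum cut problem.}
In \cite{CCKK}, the cuts of large fractional capacity are handled by independent sampling, which already costs a factor of $\log n$. We avoid this by first buying a well-connected subgraph. The algorithm is Kruskal's, with connected components replaced by the strong components of Bencz\'ur and Karger~\cite{BK}.

\begin{lemma}\label{lem:greedy}
Suppose that $0<u_e\le k$ for all $e$, and that some $x\in[0,1]^E$ satisfies $\sum_{e\in\delta(X)}u_ex_e\ge k$ for every cut $X$. Without knowing $x$, we can find in polynomial time a set $A_0\subseteq E$ with $w(A_0)\le5\,w\cdot x$ in which every cut has capacity at least $k/4$.
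\end{lemma}
\begin{proof}
Let $\kappa=k/4$. Given $A\subseteq E$, call $W\subseteq V$ \emph{strong} if every cut of the subgraph of $A$ induced on $W$ has capacity at least $\kappa$. Singletons are strong, and the union of two intersecting strong sets is strong. So the maximal strong sets, which we call \emph{blocks}, partition $V$. They can be computed by repeatedly splitting along cuts of capacity less than $\kappa$, and they can only merge as $A$ grows.

A union of $j\ge2$ blocks is not strong. Its induced subgraph therefore has a cut of capacity less than $\kappa$, and this cut splits no block. By induction on $j$,
\begin{equation}\label{eq:blocks}
\text{the edges of $A$ that join distinct blocks, among any $j$ blocks, have capacity at most $\kappa(j-1)$.}
\end{equation}

The algorithm starts with $A=\emptyset$ and scans the edges in increasing order of $r_e=w_e/u_e$. It adds an edge to $A$ if its endpoints currently lie in different blocks. Let $A_0$ be the final set.

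Fix $\tau\ge0$, and suppose there are $j$ blocks once all edges with $r_e\le\tau$ have been scanned. Assume $j\ge2$. Summing the cut constraints of the blocks shows that the edges joining distinct blocks have $\sum u_ex_e\ge jk/2$. Every scanned edge that joins distinct blocks was added to $A$, so by \eqref{eq:blocks} the scanned edges contribute at most $jk/4$ to this sum. Hence
\begin{equation}\label{eq:lpbig}
\sum_{e:\,r_e>\tau}u_ex_e\ \ge\ jk/4 .
\end{equation}
For $\tau=\max_e r_e$ the left side is zero. So there is a single block at the end, and every cut of $A_0$ has capacity at least $\kappa$.

Each added edge joins distinct blocks when it is added, and becomes internal to a block at some step. Consider a step that adds an edge $e$ and reduces the number of blocks by $s\ge1$. By \eqref{eq:blocks}, the edges that become internal in this step have capacity at most $\kappa s+u_e\le 5ks/4$. So the edges of $A_0$ with $r_e>\tau$ have capacity at most $5k(j-1)/4$. Together with \eqref{eq:lpbig}, this gives
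\[\sum_{e\in A_0:\,r_e>\tau}u_e\ \le\ 5\sum_{e:\,r_e>\tau}u_ex_e .\]
This also holds when $j=1$, as the left side is then zero. Integrating over $\tau\geq 0$ gives $w(A_0)\le5\,w\cdot x$.
\end{proof}

\paragraph{From cuts to intervals.}
For the rest of this section, fix $H,\lambda,\alpha,\cC$ and $E$ as in the $\alpha$-cut cover problem. A linear order of $V$ \emph{suits} a cut $X$ if it can be divided into at most $8\alpha+1$ intervals, each contained in $X$ or disjoint from $X$.

\begin{lemma}\label{lem:orders}
We can find in polynomial time at most $1+2\alpha\log n$ linear orders of $V$ such that each cut in $\cC$ is suited by one of them.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:count}, $|\cC|\le n^{2\alpha}$. So it is enough to find, for any non-empty $\cC'\subseteq\cC$, one order that suits at least half of $\cC'$. We then discard those cuts and repeat.

Let $\ell(a,b)$ be the number of cuts in $\cC'$ that separate $a$ from $b$. Let $T$ be a minimum spanning tree of the complete graph on $V$ with lengths $\ell$. For an integer $\tau\ge1$, let $n_\tau$ be the number of components of the graph formed by the pairs with $\ell(a,b)<\tau$. Then $\ell(T)=\sum_{\tau\geq1}(n_\tau-1)$.

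Let $h$ denote the edge weights of $H$. If $n_\tau\ge2$, the edges of $H$ between distinct components have weight at least $n_\tau\lambda/2$, and all of them have length at least $\tau$. Therefore
\[\ell(T)\ \le\ \frac2\lambda\sum_{\tau\ge1}\ \sum_{f\in H:\,\ell(f)\ge\tau}h_f\ =\ \frac2\lambda\sum_{f\in H}h_f\,\ell(f)\ \le\ 2\alpha|\cC'|.\]
The last step uses that $\sum_f h_f\ell(f)$ is the total weight of the cuts in $\cC'$.

Now $\ell(T)$ is the total number of crossings between edges of $T$ and cuts in $\cC'$. So at least half of these cuts are crossed by at most $4\alpha$ edges of $T$. An Euler tour of $T$ crosses such a cut at most $8\alpha$ times. The order in which the tour first visits the vertices therefore suits the cut.
\end{proof}

\paragraph{From intervals to orthants.}
Given three linear orders $\le_1,\le_2,\le_3$ on a finite set, an \emph{orthant} is an intersection of three initial segments, one from each order. The following bound is well known, and has a short direct proof.

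\begin{lemma}\label{lem:orth}
A set of $z$ elements with three linear orders has at most $2t^2z$ non-empty orthants of size at most $t$.
\end{lemma}
\begin{proof}
Let $S$ be such an orthant, and let $a$ and $b$ be its last elements in $\le_1$ and $\le_2$ respectively. Then $S$ consists of the first $|S|$ elements, in $\le_3$, of $\{e:e\le_1a,\ e\le_2b\}$. So each pair $(a,b)$ arises from at most $t$ orthants.

Suppose $b\le_3a$, and let $Q=\{e:e\le_1a,\ e\le_3a\}$. Then $b\in Q$, and every $e\in Q$ with $e\le_2b$ lies in $S$. So $b$ is among the first $t$ elements of $Q$ in $\le_2$. As $Q$ depends only on $a$, there are at most $tz$ such pairs. The case $a\le_3b$ is symmetric.
\end{proof}

We can now state the representation on which everything else rests.

\begin{lemma}\label{lem:geom}
We can construct in polynomial time a $\phi$-sparse family $\cR$ of subsets of $E$, with $\phi=O(\alpha\log^3n)$, such that for every $X\in\cC$ and every $\theta$, the set $\delta_\theta(X)$ is a disjoint union of at most $(8\alpha+1)^2$ ranges of $\cR$.
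\end{lemma}
\begin{proof}
Take the orders from Lemma~\ref{lem:orders}. In each order, number the vertices $1,\dots,n$, and let $L=\lceil\log n\rceil$. A \emph{dyadic interval} of level $i\in\{0,\dots,L\}$ is a set $\{s2^i+1,\dots,(s+1)2^i\}$ with $s\ge0$ an integer. Call an interval \emph{anchored} if it is a prefix or a suffix of a dyadic interval. Every interval is a disjoint union of at most two anchored intervals. Indeed, a singleton is anchored, and a longer interval can be split at the midpoint of the smallest dyadic interval containing it.

For each order $\pi$, each pair of anchored intervals $I,J$, and each $\theta$, the family $\cR$ contains the range
\[R(\pi,I,J,\theta)=\{e\in E:\text{ the earlier endpoint of $e$ is in $I$, the later one is in $J$, and }u_e\ge\theta\}.\]
There are polynomially many distinct ranges.

Let $X\in\cC$, let $\pi$ suit $X$, and consider the corresponding division into at most $8\alpha+1$ intervals. There are at most $(8\alpha+1)^2/4$ pairs consisting of one interval inside $X$ and one outside. Every edge of $\delta(X)$ joins exactly one such pair. Splitting both intervals of a pair into anchored ones divides its edges of priority at least $\theta$ into at most four ranges. This gives the required decomposition.

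To bound the sparsity, we classify the ranges by $\pi$, by the levels of the two dyadic intervals that define $I$ and $J$, and by whether each of $I,J$ is a prefix or a suffix. There are at most $4(L+1)^2(1+2\alpha\log n)$ classes.

Fix a class and a set $F\subseteq E$. Partition $F$ according to which dyadic intervals, of the two given levels, contain the earlier and the later endpoint of an edge. Each range of the class meets at most one part. Within a part, order the edges in three ways: by earlier endpoint, by later endpoint, and by decreasing priority. Each of the first two orders is increasing for prefixes and decreasing for suffixes, and ties are broken arbitrarily. Every trace of the class in this part is an orthant for these three orders. By Lemma~\ref{lem:orth}, summed over the parts, the class has at most $2t^2|F|$ traces of size at most $t$. So we can take $\phi=8(L+1)^2(1+2\alpha\log n)$.
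\end{proof}

\section{Capacitated cover of near-minimum cuts}\label{sec:cover}
We first prove a rounding theorem that does not mention demands. It preserves all near-minimum cuts, at all priority thresholds, simultaneously.

\begin{theorem}\label{thm:round}
There is an explicit integer $\Delta=O(\alpha^2\log(\alpha\log n))$, depending only on $\alpha$ and $n$, with the following property. Given $H,\cC,E$ as above and $y\in[0,1]^E$, we can find in deterministic polynomial time a set $F\subseteq E$ with $w(F)\le4\,w\cdot y$ such that
\[|F\cap\delta_\theta(X)|\ \ge\ y(\delta_\theta(X))/2-\Delta\qquad\text{for all }X\in\cC\text{ and all }\theta.\]
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:sample} to the family $\cR$ of Lemma~\ref{lem:geom}, and add up its guarantees over the disjoint ranges that make up $\delta_\theta(X)$. We can take $\Delta=\lceil(8\alpha+1)^2C\log\phi\rceil$.
\end{proof}

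We now prove Theorem~\ref{thm:cover}. The KC inequalities supply enough slack to absorb the additive error $\Delta$.

\paragraph{The algorithm.}
Let $B=2\Delta+2$, and let $\LP$ be the value of the KC relaxation. By Lemma~\ref{lem:ell}, we find $x$ with $w\cdot x\le2\LP$ that satisfies \eqref{eq:kc} for $A=\{e:x_e\ge1/B\}$ and all $X\in\cC$. For $e\in E\setminus A$, set $y_e=Bx_e\le1$. Apply Theorem~\ref{thm:round} to $y$, with candidate edges $E\setminus A$, to obtain $F\subseteq E\setminus A$. Output $A\cup F$.

The cost is at most
\[B\sum_{e\in A}w_ex_e+4B\sum_{e\notin A}w_ex_e\ \le\ 8B\cdot\LP .\]
So Theorem~\ref{thm:cover} follows from the next claim.

\begin{claim}
The set $A\cup F$ meets every demand.
\end{claim}
\begin{proof}
Fix $X\in\cC$ with $d=d_X(A)>0$. For $\sigma\in(0,d]$, let $S_\sigma=\{e\in\delta(X)\setminus A:c_e(X)\ge\sigma\}$. Since $g_X$ is non-decreasing, $S_\sigma=\delta_\theta(X)\setminus A$ for some $\theta$. So $|F\cap S_\sigma|\ge y(S_\sigma)/2-\Delta$. Integrating over $\sigma$ and then using \eqref{eq:kc},
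\begin{align*}
\sum_{e\in F\cap\delta(X)}\min\{c_e(X),d\}&=\int_0^d|F\cap S_\sigma|\,d\sigma\\
&\ge\frac12\sum_{e\in\delta(X)\setminus A}\min\{c_e(X),d\}\,y_e-\Delta d\ \ge\ \frac{Bd}2-\Delta d\ =\ d.\qedhere
\end{align*}
\end{proof}

\subsection{$O(\log\log n)$ approximation for Cap-$k$-ECSS}\label{sec:ecss}
We prove a more general statement, whose case $\gamma=1$ is Theorem~\ref{thm:main}. It includes the nearly uniform problem of \cite{CCKK}. There, every pair of vertices has a requirement in $[k,\gamma k]$, and the demand of a cut is the largest requirement that it separates.

\begin{theorem}\label{thm:nearly}
Suppose that every cut $X$ must receive capacity at least $d_X$, where $k\le d_X\le\gamma k$ and $d_X$ is computable in polynomial time. Then a feasible solution of cost $O(\gamma^2\log(\gamma\log n))\cdot\LP$ can be found in time $n^{O(\gamma)}$ times a polynomial in the input size, where $\LP$ is the value of the KC relaxation.
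\end{theorem}
\begin{proof}
Let $x^*$ be an optimal solution of the KC relaxation. It is used only in the analysis. Since $d_X\ge k$, we have $\min\{u_e,k\}/k\ge\min\{u_e,d_X\}/d_X$. So \eqref{eq:kc} with $A=\emptyset$ gives $\sum_{e\in\delta(X)}\min\{u_e,k\}\,x^*_e\ge k$ for every cut. Lemma~\ref{lem:greedy}, applied to the capacities $\min\{u_e,k\}$, returns a set $A_0$ of cost at most $5\LP$ in which every cut has capacity at least $k/4$.

Let $H$ be the graph $A_0$ weighted by $u$, and set $\lambda=k/4$ and $\alpha=\lceil4\gamma\rceil$. A cut whose demand is not met by $A_0$ has weight less than $\gamma k\le\alpha\lambda$ in $H$. So the family $\cC$ of these cuts can be listed using Theorem~\ref{thm:count}.

What remains is an $\alpha$-cut cover instance with candidates $E\setminus A_0$, demands $d_X(A_0)$ and profiles $g_X(u)=u$. Its KC inequality for a set $A$ is the original inequality for $A_0\cup A$. Hence the restriction of $x^*$ is feasible for its relaxation, which therefore has value at most $\LP$. Theorem~\ref{thm:cover} completes the proof.
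\end{proof}

\subsection{Further applications of Theorem~\ref{thm:round}}\label{sec:appl}
Theorem~\ref{thm:round} also handles requirements that are not linear. In $(p,q)$-FGC, a set of edges is feasible exactly when every cut contains at least $p$ of its safe edges \emph{or} at least $p+q$ of its edges in total. We say that such a cut is \emph{satisfied}. The edge weights used below are from \cite{BCHI}, and inequality \eqref{eq:fgc} is a variant of those in \cite{IV}.

\begin{proof}[Proof of Theorem~\ref{thm:fgc}]
Give weight $p+q$ to safe edges and weight $p$ to unsafe edges, and let $k=p(p+q)$. All weights are at most $k$. A satisfied cut has weight at least $k$. An unsatisfied cut has weight less than $p(p+q)+qp\le2k$.

Apply Lemma~\ref{lem:greedy} with these weights as capacities, and with $x$ the indicator vector of an optimal solution. We obtain $A_0$ of cost at most $5\,\OPT$ whose minimum cut has weight at least $\lambda=k/4$. The cuts not satisfied by $A_0$ have weight at most $8\lambda$, so we can list them. Call this list $\cC$. From now on the candidate edges are $E'=E\setminus A_0$. Safe edges get priority $2$ and unsafe edges get priority $1$, so that $\delta_2(X)$ is the set of safe edges in $\delta(X)=\delta_1(X)$.

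Let $A\subseteq E'$, and let $X\in\cC$ be a cut not satisfied by $A_0\cup A$. Define the positive integers
\[a=p-|(A_0\cup A)\cap\delta_2(X)|,\qquad b=p+q-|(A_0\cup A)\cap\delta_1(X)|,\]
and let $D_i=\delta_i(X)\setminus(A_0\cup A)$ for $i=1,2$. Every feasible solution contains $a$ edges of $D_2$ or $b$ edges of $D_1$. So its indicator vector satisfies
\begin{equation}\label{eq:fgc}
\frac{x(D_2)}a+\frac{x(D_1)}b\ \ge\ 1 .
\end{equation}

Let $\Delta$ be as in Theorem~\ref{thm:round} for $\alpha=8$, and let $B=4\Delta+4$. By Lemma~\ref{lem:ell}, we find $x\in[0,1]^{E'}$ with $w\cdot x\le2\,\OPT$ that satisfies \eqref{eq:fgc} for $A=\{e:x_e\ge1/B\}$. Apply Theorem~\ref{thm:round} to $y=Bx$ on $E'\setminus A$, and let $F$ be the result. We output $A_0\cup A\cup F$, which costs at most $(5+8B)\OPT=O(\log\log n)\cdot\OPT$.

Consider a cut not satisfied by $A_0\cup A$. One of the two terms in \eqref{eq:fgc} is at least $1/2$. If it is the first, then
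\[|F\cap D_2|\ \ge\ Ba/4-\Delta\ =\ (\Delta+1)a-\Delta\ \ge\ a,\]
and the cut has $p$ safe edges. If it is the second, then $|F\cap D_1|\ge b$ in the same way, and the cut has $p+q$ edges.
\end{proof}

\subsection{A matching integrality gap for $\alpha$-cut cover}\label{sec:gap}
We now prove Theorem~\ref{thm:gap}. The example is a priority version of a totally unimodular system, of the kind studied in \cite{CGK,CGKS}, and is modeled on the $\eps$-net lower bounds of Pach and Tardos~\cite{PT}. Its purpose is to show that Theorem~\ref{thm:cover} is tight, and we claim no novelty for the underlying set system.

\paragraph{A set cover instance.}
Let $K\ge4$ and take a complete binary tree of height $K$. Call its leaves \emph{rows}, and number them $1,\dots,2^K$ from left to right. For an internal node $v$, let $[l_v,h_v]$ be the rows below the \emph{left} child of $v$. List the $M=2^K-1$ internal nodes as $v_1,\dots,v_M$ by the recursive rule: right subtree, left subtree, root. Then every node follows its descendants, and $l_{v_j}$ is non-increasing in $j$.

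There is one \emph{item} for each binary string $\sigma$ of length $j\in\{1,\dots,M\}$ that ends in $1$. It belongs to the node $v_j$ and costs $2^{-j}\,2^{-\mathrm{depth}(v_j)}$, where the root has depth $0$.

For $\omega\in\{0,1\}^M$ and a row $r$, say that $v_j$ is \emph{active} for $(\omega,r)$ if $\omega_j=1$ and $r\in[l_{v_j},h_{v_j}]$. In this case the item $\omega_1\cdots\omega_j$ \emph{covers} $(\omega,r)$. We must cover every pair $(\omega,r)$ that has at least $K/4$ active nodes.

The items have total cost $K/2$. So assigning $4/K$ to every item gives a fractional cover of cost $2$.

\begin{claim}\label{cl:gap}
Every integral cover costs at least $K/4$.
\end{claim}
\begin{proof}
Fix a cover and choose $\omega$ uniformly at random. Say that $v_j$ is \emph{bought} if $\omega_1\cdots\omega_j$ is an item of the cover. The cost of the cover is $\sum_v2^{-\mathrm{depth}(v)}\Pr[v\text{ is bought}]$.

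For a node $v$, consider the rows $r$ below $v$ for which no active node in the subtree of $v$ is bought. The rightmost row below $v$ is always one of them. Let $G(v)$ be the largest number of active nodes in the subtree of $v$ that any such row has. Then $G=0$ at the leaves, and feasibility gives $G(\mathrm{root})<K/4$.

Let $v=v_j$, and let $G_L$ and $G_R$ be the values of $G$ at its left and right children. If $v$ is bought, then $G(v)=G_R$. Otherwise $G(v)=\max\{G_R,G_L+\omega_j\}$. Condition on $\omega_1,\dots,\omega_{j-1}$. This fixes $G_L$ and $G_R$, and determines whether $v$ is bought when $\omega_j=1$. We claim that
\[\E[G(v)]+\Pr[v\text{ is bought}]\ \ge\ \frac{G_L+G_R}2+\frac12 .\]
If $G_R>G_L$, this holds because $G(v)\ge G_R\ge G_L+1$. Suppose $G_R\le G_L$. If $v$ is bought when $\omega_j=1$, then $\E[G(v)]=(G_L+G_R)/2$ and $v$ is bought with probability $1/2$. If not, then $\E[G(v)]=G_L+1/2$. So the inequality holds in all cases.

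Now remove the conditioning, multiply by $2^{-\mathrm{depth}(v)}$, and sum over the internal nodes. The sum telescopes to $\E[G(\mathrm{root})]+\text{cost}\ge K/2$.
\end{proof}

\paragraph{Embedding in a cycle.}
Let $T$ be the tree of all binary strings of length at most $M$, and take a closed Euler tour of $T$. The cycle $H$ has one vertex for each traversal of an edge of $T$. Two consecutive traversals are separated by a visit to a node of $T$, and we join their vertices by a path of $2^K$ unit-weight edges that represents this visit. Then $n\le2^{M+K+2}$, so $K\ge\log\log n-1$.

Let $m$ be an integer larger than the number of items. An item $\sigma$ belonging to $v$ becomes a candidate edge with the same cost and with capacity $m^{h_v}$. It joins the two traversals of the edge between $\sigma$ and its parent in $T$. Deleting one edge of $H$ in a visit to $s$ and one in a visit to $t$ defines a minimum cut of $H$. The candidates crossing this cut are exactly those whose edge of $T$ lies on the $s$--$t$ path.

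Consider a pair $(\omega,r)$ that must be covered. Let $j$ be the first index with $l_{v_j}\le r$, and let $s=\omega_1\cdots\omega_{j-1}$. Take the cut defined by the $r$-th edge in the visit to the leaf $\omega$ and any edge in a visit to $s$. Give it demand $m^r$. Different pairs give different cuts.

The candidates crossing this cut are the items that are prefixes of $\omega$ and belong to a node $v$ with $l_v\le r$. Those with $h_v\ge r$ are exactly the items covering $(\omega,r)$, and each of them meets the demand alone. The others have total capacity less than $m^r$. So the integral solutions are exactly the covers above.

Finally, $x\equiv4/K$ satisfies \eqref{eq:kc}. Indeed, if the cut has residual demand $d>0$ with respect to $A$, then $A$ contains none of the at least $K/4$ covering items, and each of these contributes $4d/K$. By Claim~\ref{cl:gap}, the integrality gap is at least $K/8=\Omega(\log\log n)$. This proves Theorem~\ref{thm:gap}.

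{\small
\begin{thebibliography}{99}
\bibitem{AHM} D.~Adjiashvili, F.~Hommelsheim, and M.~M\"uhlenthaler. Flexible graph connectivity. \emph{Mathematical Programming}, 2022.
\bibitem{AES} B.~Aronov, E.~Ezra, and M.~Sharir. Small-size $\eps$-nets for axis-parallel rectangles and boxes. \emph{SIAM Journal on Computing}, 2010.
\bibitem{BCGI} I.~Bansal, J.~Cheriyan, L.~Grout, and S.~Ibrahimpur. Improved approximation algorithms by generalizing the primal-dual method beyond uncrossable functions. In \emph{ICALP}, 2023.
\bibitem{BCKS} I.~Bansal, J.~Cheriyan, S.~Khanna, and M.~Simmons. Improved approximation algorithms for capacitated network design and flexible graph connectivity. In \emph{ICALP}, 2025.
\bibitem{BB} N.~Bansal and J.~Batra. Non-uniform geometric set cover and scheduling on multiple machines. In \emph{SODA}, 2021. arXiv:1907.05473.
\bibitem{BP} N.~Bansal and K.~Pruhs. Weighted geometric set multi-cover via quasi-uniform sampling. \emph{Journal of Computational Geometry}, 2016.
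\bibitem{BK} A.~Bencz\'ur and D.~Karger. Randomized approximation schemes for cuts and flows in capacitated graphs. \emph{SIAM Journal on Computing}, 2015.
\bibitem{BCHI} S.~Boyd, J.~Cheriyan, A.~Haddadan, and S.~Ibrahimpur. Approximation algorithms for flexible graph connectivity. \emph{Mathematical Programming}, 2024.
\bibitem{CFLP} R.~Carr, L.~Fleischer, V.~Leung, and C.~Phillips. Strengthening integrality gaps for capacitated network design and covering problems. In \emph{SODA}, 2000.
\bibitem{CCKK} D.~Chakrabarty, C.~Chekuri, S.~Khanna, and N.~Korula. Approximability of capacitated network design. In \emph{IPCO}, 2011; \emph{Algorithmica}, 2015.
\bibitem{CGK} D.~Chakrabarty, E.~Grant, and J.~K\"onemann. On column-restricted and priority covering integer programs. In \emph{IPCO}, 2010.
\bibitem{CDFSW} T.~M. Chan, T.~C. van Dijk, K.~Fleszar, J.~Spoerhase, and A.~Wolff. Stabbing rectangles by line segments: how decomposition reduces the shallow-cell complexity. In \emph{ISAAC}, 2018.
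\bibitem{CGKS} T.~M. Chan, E.~Grant, J.~K\"onemann, and M.~Sharpe. Weighted capacitated, priority, and geometric set cover via improved quasi-uniform sampling. In \emph{SODA}, 2012.
\bibitem{CJ} C.~Chekuri and R.~Jain. Approximation algorithms for network design in non-uniform fault models. In \emph{ICALP}, 2023.
\bibitem{GGPSTW} M.~Goemans, A.~Goldberg, S.~Plotkin, D.~Shmoys, \'E.~Tardos, and D.~Williamson. Improved approximation algorithms for network design problems. In \emph{SODA}, 1994.
\bibitem{IV} S.~Ibrahimpur and L.~V\'egh. An $O(\log n)$-approximation algorithm for $(p,q)$-flexible graph connectivity via independent rounding. In \emph{IPCO}, 2025.
\bibitem{Kar} D.~Karger. Minimum cuts in near-linear time. \emph{Journal of the ACM}, 2000.
\bibitem{KS} D.~Karger and C.~Stein. A new approach to the minimum cut problem. \emph{Journal of the ACM}, 1996.
\bibitem{NNI} H.~Nagamochi, K.~Nishimura, and T.~Ibaraki. Computing all small cuts in an undirected network. \emph{SIAM Journal on Discrete Mathematics}, 1997.
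\bibitem{PT} J.~Pach and G.~Tardos. Tight lower bounds for the size of epsilon-nets. \emph{Journal of the AMS}, 2013.
\bibitem{Var} K.~Varadarajan. Weighted geometric set cover via quasi-uniform sampling. In \emph{STOC}, 2010.
\end{thebibliography}}

\appendix
\section{Quasi-uniform Sampling with Additive Error}\label{app}
We prove Lemma~\ref{lem:sample}. As in \cite{Var,CGKS,BP}, we repeatedly discard about half of the elements, and use a degeneracy order to repair the ranges that lose too many.

\begin{lemma}\label{lem:half}
Let $\cR$ be $\phi$-sparse, let $F\subseteq E$ and $\eps\in(0,1/2)$, and put $g=3\eps^{-1}\lceil\log(\phi/\eps)\rceil$. We can find in deterministic polynomial time a set $F'\subseteq F$ with $w(F')\le(\frac12+\eps)\,w(F)$ and
\[|R\cap F'|\ \ge\ \big(\tfrac12-\eps\big)|R\cap F|-g\qquad\text{for all }R\in\cR.\]
\end{lemma}
\begin{proof}
Summing over the traces $S$ of $\cR$ on $F$,
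\[\sum_{e\in F}\ \sum_{S\ni e}|S|^{-5}=\sum_S|S|^{-4}\le\phi|F|\sum_{t\ge1}t^{-2}\le2\phi|F| .\]
So some $e\in F$ has $\sum_{S\ni e}|S|^{-5}\le2\phi$. Place this element last, and recurse on the others. This gives an order $e_1,\dots,e_N$ of $F$ with the following property. If $\cS_j$ is the set of traces on $\{e_1,\dots,e_j\}$ that contain $e_j$, then $\sum_{S\in\cS_j}|S|^{-5}\le2\phi$.

Let $F_0$ contain each element of $F$ independently with probability $1/2$. Call a set $S$ \emph{deficient} if $|S\cap F_0|<(\frac12-\eps)|S|-g$. Define
\[F'=F_0\cup\{e_j:\text{some }S\in\cS_j\text{ is deficient}\}.\]

We first check the ranges. Let $t=|R\cap F|$, and let $S_i$ consist of the first $i$ elements of $R\cap F$. If $e_j$ is the last element of $S_i$, then $S_i\in\cS_j$. Let $i\ge0$ be the largest index such that $S_i$ is not deficient. It exists because $S_0=\emptyset$ is not deficient. The remaining $t-i$ elements of $R\cap F$ all lie in $F'$. So for every choice of $F_0$,
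\[|R\cap F'|\ \ge\ \big(\tfrac12-\eps\big)i-g+(t-i)\ \ge\ \big(\tfrac12-\eps\big)t-g.\]

We now bound the cost. By Hoeffding's inequality and $e^{-s}\le120/s^5$, a set of size $t\geq 1$ is deficient with probability at most
\[\exp\!\big(-2(\eps t+g)^2/t\big)\ \le\ e^{-2\eps^2t}\,e^{-4\eps g}\ \le\ 4\eps^{-10}\,t^{-5}\,(\eps/\phi)^{12}.\]
So the expected number of deficient sets in $\cS_j$ is at most $8\eps^2\phi^{-11}\le\eps$. The quantity
\[w(F_0)+\sum_jw_{e_j}\cdot|\{S\in\cS_j:S\text{ is deficient}\}|\]
is an upper bound on $w(F')$, and its expectation is at most $(\frac12+\eps)w(F)$. Its conditional expectations are weighted sums of polynomially many binomial tail probabilities. Hence the method of conditional expectations finds a suitable $F_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Round each positive $y_e$ up to the nearest number of the form $2^{-i}$, with $i\geq 0$ an integer. Call the resulting vector $z$, so that $y\le z\le2y$. We process the exponents $i$ in decreasing order, from the largest one that occurs down to $1$. There are polynomially many such stages.

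In stage $i$, apply Lemma~\ref{lem:half} to $\{e:z_e=2^{-i}\}$ with $\eps_i=1/(8i^2)$, and let $g_i$ be the corresponding value of $g$. Double $z_e$ for the elements that are kept, and set $z_e=0$ for the others. After stage $1$, the vector $z$ is the indicator of a set $F$.

Stage $i$ multiplies $w\cdot z$ by at most $1+2\eps_i$. Since $\sum_i2\eps_i=\pi^2/24<1/2$, we get $w(F)\le e^{1/2}\cdot2\,w\cdot y\le4\,w\cdot y$.

Now fix $R\in\cR$, and suppose that it has $t$ elements of value $2^{-i}$ at the start of stage $i$. Then $2^{-i}t\le z(R)$, and the new value of $z(R)$ is at least
\[z(R)-2^{-i}t+2^{1-i}\Big(\big(\tfrac12-\eps_i\big)t-g_i\Big)\ \ge\ (1-2\eps_i)\,z(R)-2^{1-i}g_i .\]
We have $\prod_i(1-2\eps_i)\ge1/2$. Also $g_i=24i^2\lceil\log(8i^2\phi)\rceil$, so $\sum_i2^{1-i}g_i\le C\log\phi$ for an absolute constant $C$. Hence $|F\cap R|\ge y(R)/2-C\log\phi$.
\end{proof}

\end{document}
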